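\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Arbitrary Topology of Nodal Sets of Harmonic Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \(n\ge3\). We prove that every nonempty closed smooth hypersurface of \(S^n\) which is invariant under the antipodal map is isotopic to the entire nodal set of a spherical harmonic, in every sufficiently large degree of the appropriate parity. Hence harmonic polynomials realize the same nonempty isotopy types of nonsingular hypersurfaces in \(\RP^n\) as arbitrary polynomials. This was known on \(S^2\), while earlier results in higher dimensions prescribe only some components of the nodal set. For \(n\ge 7\), the method also gives harmonic functions on the unit ball of \(\R^n\), with frequency less than \(n\), whose nodal sets in \(B_{1/2}(0)\) are regular and have any prescribed finitely presented fundamental group.
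\end{abstract}

\maketitle

\section{Introduction}

Let \(u\) be a nonzero harmonic polynomial on \(\R^{n+1}\), homogeneous of degree \(k\ge1\). Its restriction to \(S^n\) is a Laplace eigenfunction, with nodal set
\[
    Z(u)\coloneqq\{u=0\}\cap S^n .
\]
We call \(Z(u)\) regular if \(\nabla u\) does not vanish on it. It is then a nonempty closed smooth hypersurface, invariant under \(x\mapsto-x\). Any invariant hypersurface \(\Sigma\) has a defining function which is either even or odd, according as the class of \(\Sigma/\pm\) in \(H_{n-1}(\RP^n;\mathbb Z_2)\) vanishes or not. We call this the parity of \(\Sigma\). The parity of \(Z(u)\) is that of \(k\).

The cones over the sets \(Z(u)\) are the tangent cones to nodal sets of harmonic functions. This leads to a basic problem.

\begin{question}\label{question}
    Which hypersurfaces of \(S^n\) occur, up to isotopy, as nodal sets of homogeneous harmonic polynomials?
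\end{question}

Without harmonicity, the answer goes back to Seifert \cite{Sei}: one approximates a defining function by a polynomial, and every invariant hypersurface occurs. No such approximation is possible with harmonic polynomials. The set \(Z(u)\) is \(O(1/k)\)-dense in the sphere, so for large \(k\) it is far from any fixed \(\Sigma\).

On \(S^2\), Stern \cite{Ste} and Lewy \cite{Lew} found spherical harmonics of high degree with only one or two nodal curves. Eremenko, Jakobson and Nadirashvili \cite{EJN} then answered Question \ref{question} for \(n=2\), by showing that every nonempty invariant system of disjoint curves occurs. In higher dimensions, Enciso, Peralta-Salas and Torres de Lizaur \cite{EPT} showed that a closed hypersurface of \(\R^n\) appears among the components of some \(Z(u)\). See also Canzani and Sarnak \cite{CS} for random waves, and \cite{EP13} for entire harmonic functions. These constructions give no control over the remaining components. The whole nodal set of an eigenfunction can be prescribed if one may choose the metric \cite{EP15}. For the round metric and \(n\ge3\), we know of no earlier classification.

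Our main result answers Question \ref{question} for regular nodal sets in all these dimensions.

\begin{theorem}\label{thm:main}
    Let \(n\ge3\), and let \(\Sigma=-\Sigma\) be a nonempty closed smooth hypersurface of \(S^n\), not necessarily connected. For every sufficiently large \(k\) with the parity of \(\Sigma\), there is a homogeneous harmonic polynomial \(u\) of degree \(k\) on \(\R^{n+1}\) such that:
    \begin{enumerate}[label=\textup{(\roman*)}]
        \item \(Z(u)\) is regular;
        \item a smooth isotopy of \(S^n\), commuting with the antipodal map, carries \(\Sigma\) onto \(Z(u)\).
    \end{enumerate}
    The same holds if \(u\) is required instead to be harmonic in the first \(n\) variables.
\end{theorem}

For instance, given a closed connected hypersurface \(\Gamma\subset\R^n\), there are spherical harmonics of every large even degree whose nodal set consists of exactly two copies of \(\Gamma\). On \(S^3\) these can be tori of any knot type. In every large odd degree there are spherical harmonics with exactly two nodal domains, separated by a connected sum of two copies of \(\Gamma\). The last sentence of the theorem says that every nonempty closed hypersurface of \(\RP^n\) is isotopic to the projective zero set of a harmonic polynomial on \(\R^n\).

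Our starting point was a note of Koirala \cite{Koi}, which asks what is controlled by the frequency
\[
    \mathcal N_1(u)\coloneqq\int_{B_1(0)}|\nabla u|^2\Big/\int_{\partial B_1(0)}u^2
\]
of a harmonic function. Koirala shows that regular nodal sets can have unbounded Betti numbers at bounded frequency, contrary to a claim in \cite{LL}. Our method prescribes much finer invariants.

\begin{theorem}\label{thm:frequency}
    Let \(n\ge4\), and let \(U\subset\R^{n-2}\) be a compact connected domain with smooth boundary. There is a harmonic polynomial \(u\) on \(\R^n\) with \(\mathcal N_1(u)<n\) such that \(\{u=0\}\cap B_{1/2}(0)\) is regular and diffeomorphic to \(\partial(U\times D^2)\) with \(n-1\) points removed.
\end{theorem}

This manifold retracts onto \(U\) and has the same fundamental group. Every finite \(2\)-complex embeds in \(\R^5\), so for \(n\ge7\) all finitely presented groups occur.

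Here is the idea of the proof. The three-dimensional example in \cite{Koi} perturbs \(\re\zeta^2\), where \(\zeta=x+iy\). After rescaling near the \(z\)-axis, it becomes \(\re(\zeta^2+\cos\lambda z)\). Perturbing \(\re\zeta^d\) in the same way produces the real part of an arbitrary family of monic polynomials. We show that on the sphere such families account for every hypersurface.

We slice \(S^n\) by the two-dimensional hemispheres bounded by a fixed great circle. The maximum principle forbids closed nodal curves in these slices. We remove all closed curves from the slices of \(\Sigma\) by an isotopy, which pulls thin pieces of \(\Sigma\) across the great circle. Uniformization then converts the slices into a family of polynomials. Finally, we raise the degree without changing the topology, until the family extends to a homogeneous polynomial.

For surfaces in \(S^3\), removing closed leaves is a familiar step in the theory of braid and open book foliations \cite{Ben,IK}. Our removal of centers is in the spirit of Saeki's elimination of definite folds \cite{Sae}. The realization of a single planar forest by a harmonic polynomial is used in \cite{EJN}; see also \cite{AC}. Lemma \ref{lem:cover} below is a version with parameters.

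\section{Proof of the main theorem}

Write points of \(\R^{n+1}\) as
\[
    (\zeta,z)\in\C\times\R^{n-1},\qquad \zeta=x+iy=re^{i\phi}.
\]
Let \(S\) be the unit sphere of \(\R^{n-1}\), and let \(\mathcal C\coloneqq S^n\cap\{z=0\}\). Central projection identifies \(S^n\setminus\mathcal C\) with \(\C\times S\), and the antipodal map becomes \((\zeta,s)\mapsto(-\zeta,-s)\). A function is \emph{symmetric} if it is even or odd under this map. A smooth real function is \emph{regular} if zero is a regular value. A disk in \(S\) means a smoothly embedded closed \((n-2)\)-ball.

\subsection{Slices and bands}

A \emph{pattern} is the zero set of a regular symmetric function on \(\C\times S\) which, for large \(r\), coincides with \(\{\phi\in\Theta\}\times S\) for a finite set \(\Theta\). Its closure in \(S^n\) is a smooth invariant hypersurface. Two patterns are \emph{equivalent} if their closures are isotopic through invariant hypersurfaces. By isotopy extension in \(\RP^n\), such an isotopy is induced by an equivariant isotopy of \(S^n\). Making \(\Sigma\) transverse to \(\mathcal C\) and straightening it there, we may assume that it is the closure of a pattern.

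More generally, let \(M\) be a compact manifold, and let \(Z\) be the zero set of a regular function \(f\) on \(\C\times M\). The \emph{slice} over \(b\in M\) is \(Z_b\coloneqq\{\zeta:f(\zeta,b)=0\}\). A \emph{tangency} is a point of \(Z\) where \(\nabla_\zeta f=0\).

\begin{definition}
    The function \(f\), and its zero set, are \emph{admissible} if:
    \begin{enumerate}[label=(A\arabic*)]
        \item near the set of tangencies there is a smooth family of positively oriented complex structures on the planes \(\C\times\{b\}\), for which \(f(\cdot,b)\) is harmonic and nowhere locally constant;
        \item no slice contains a simple closed curve.
    \end{enumerate}
    For patterns, the complex structures must also be invariant under the antipodal map.
\end{definition}

Defining functions can be patched by partitions of unity. So if the tangencies form several disjoint compact sets, (A1) can be checked near each of them with a different defining function.

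We shall use one operation repeatedly. A \emph{wedge} is a closed region \(W\subset\C\), disjoint from \(-W\), bounded by one properly embedded smooth line with radial ends. The closure of \(W\times S\) in \(S^n\) is a smooth ball, since it is obtained by rotating a half-disk about an arc of \(\mathcal C\).

Let \(Z\) be a pattern disjoint from \(W\times S\). Let \(\beta:S\to[0,1]\) be smooth, with \(1/2\) as a regular value, and suppose that \(\sigma\coloneqq\{\beta\ge1/2\}\) is a disk. Suppose that over a disk containing \(\supp\beta\) in its interior we have a smooth family of arcs \(\alpha_s\) from \(\partial W\) to \(Z_s\). They should meet \(W\cup Z_s\) only at their ends, transversally and away from tangencies. On a thin neighborhood of \(\alpha_s\), take coordinates \((X,Y)\in\R^2\), depending smoothly on \(s\), in which
\[
    \partial W\cup Z_s=\{X^2-Y^2=1\},\qquad \alpha_s=[-1,1]\times\{0\}.
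\]
Fix a compactly supported cutoff \(0\le\rho\le1\) with \(\rho=1\) on \(\{X^2+Y^2\le4\}\) and \(|\nabla\rho|\le1\). The \emph{band move over \(\sigma\)} adds \(\partial W\times S\) to \(Z\), and replaces the hyperbola by
\begin{equation}\label{eq:band}
    X^2-Y^2=1-2\beta(s)\rho(X,Y).
\end{equation}
We perform the antipodal move at the same time; the two will always take place in disjoint sets. The move has three properties.

\begin{enumerate}[label=(B\arabic*)]
    \item The new pattern is equivalent to \(Z\). Indeed, shrink \(\sigma\) to a point and let it disappear. The only singular moment is modeled on \(X^2-Y^2-|t|^2=\delta\), with \(t\in\R^{n-2}\) and \(\delta\) crossing zero. So the move is a connected sum with the boundary of a ball disjoint from \(Z\).
    \item The new tangencies are the points \(X=Y=0\), \(s\in\partial\sigma\), and they satisfy (A1).
    \item As a graph, \(Z_s\) gains a disjoint line if \(s\notin\sigma\), and a line crossing it at one point if \(s\in\partial\sigma\). If \(s\) is interior to \(\sigma\), then \(Z_s\) is cut at the end of \(\alpha_s\), and both new ends are prolonged to infinity. Thus no closed curve is created, and closed curves through a cut point are destroyed.
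\end{enumerate}

A \emph{ray} is a set \(\gamma=\{re^{i\phi_0}:r\ge r_0\}\) with \(r_0>0\) and \(\phi_0\notin\Theta\). It is \emph{transverse} to \(Z_s\) if it starts off \(Z_s\), avoids the tangencies, and meets \(Z_s\) transversally. This is an open condition in \(s\), \(r_0\) and \(\phi_0\).

\begin{lemma}\label{lem:clear}
    Suppose that \(\gamma\) is transverse to \(Z_s\) for all \(s\) in a disk \(\sigma\), and let \(\sigma'\) be a disk in the interior of \(\sigma\). Finitely many band moves, in arbitrarily thin sectors around \(\pm\gamma\), make the pattern disjoint from \(\gamma\times\sigma'\). For \(s\in\sigma'\), they cut \(Z_s\) at every point of \(\gamma\cap Z_s\).
\end{lemma}

\begin{proof}
    The points of \(\gamma\cap Z_s\) are finite in number and depend smoothly on \(s\in\sigma\). Place a thin wedge around the far end of \(\gamma\). Join it along \(\gamma\) to the outermost intersection point, by a band move over a disk lying strictly between \(\sigma'\) and \(\sigma\). Choose the coordinates so that \(\gamma\) is the \(X\)-axis. When \(\beta(s)>1/2\), equation \eqref{eq:band} has no solution with \(Y=0\), so \(\gamma\) now has one intersection fewer. Repeat with smaller disks and thinner wedges.
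\end{proof}

\subsection{Saddles and centers}

A generic pattern has complicated tangencies when \(n\) is large. We first make them all nondegenerate.

\begin{lemma}\label{lem:morse}
    Every pattern is equivalent to one with the following property. There is a finite set \(G=-G\subset\C\) such that all tangencies lie in \(G\times S\), and near \(\{p\}\times S\), for \(p\in G\), the pattern is defined by the regular function
    \begin{equation}\label{eq:morse}
        q_p(\zeta-p)-c_p(s).
    \end{equation}
    Here \(q_p\) is a nondegenerate real quadratic form independent of \(s\). If \(0\in G\), then \(q_0\) is indefinite.
\end{lemma}

\begin{proof}
    Take a symmetric defining function \(f\), and \(R\) such that for \(r\ge R\) the function is independent of \(s\) and its zero set is radial. After a rotation, \(\Theta\) contains no horizontal or vertical direction. By transversality in \(\RP^n\), we may assume that the restrictions of \(f\) to \(\{x=0\}\), \(\{y=0\}\) and \(\{x=y=0\}\) are regular. Write \(\nabla'\) for the gradient in \((y,s)\).

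    By Sard's theorem, choose \(0=x_0<x_1<\cdots\), with gaps between \(h/2\) and \(h\), such that the functions \(a_j\coloneqq f(x_j,\cdot,\cdot)\) and their restrictions to \(\{y=0\}\) are regular. For \(0<\tau<h\), put
    \[
        m_j\coloneqq\tfrac12\Bigl(a_j+a_{j+1}+\sqrt{(a_j-a_{j+1})^2+\tau^2}\Bigr)>\max(a_j,a_{j+1}).
    \]
    Define \(F\) to pass from \(a_j\) to \(m_j\) on the first half of \([x_j,x_{j+1}]\), and from \(m_j\) to \(a_{j+1}\) on the second half, through convex combinations. The weights are smooth monotone functions of \(x\). They are constant near the ends of each half, and have nonzero derivative when they lie in \((0,1)\). Extend \(F\) to \(x<0\) by the symmetry of \(f\).

    Choose a smooth function \(\omega(x)\), with \(|\omega|\le1\) and the parity of \(f\), such that \(\omega'>0\) inside the first halves and \(\omega'<0\) inside the second halves. We take \(\omega\) to be a quadratic polynomial near each critical point, and \(\omega'(0)>0\) in the odd case. Let \(\chi\) be a compactly supported radial cutoff equal to \(1\) for \(r\le R+2\), and set
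    \[
        f_\theta\coloneqq f+\theta\chi\,(F+\tau\omega-f),\qquad 0\le\theta\le1.
    \]

    We claim that all \(f_\theta\) are regular if first \(h\) and then \(\tau\) are small. Choose \(c>0\) so that \(|\nabla f|\ge2c\) near the zeros of \(f\) in \(\supp\chi\), and \(|\nabla'f|\ge2c\) near those in \(\supp\nabla\chi\). Since \(\nabla'F\) is a convex combination of \(\nabla'a_j\) and \(\nabla'a_{j+1}\), we have
    \[
        f_\theta=f+O(h),\qquad \nabla'f_\theta=\nabla'f+O(h).
    \]
    A singular zero must therefore lie in the compact set where \(\chi=1\), \(|f|\le Ch\) and \(|\nabla'f|\le c\). On this set \(|\partial_xf|\ge c\), and \(a_{j+1}-a_j\) is nonzero with the sign of \(\partial_xf\). As \(\tau\to0\), the functions \(f_\theta\) converge there, with their first derivatives, to
    \[
        (1-\theta)f+\theta\bigl((1-\lambda(x))a_j+\lambda(x)a_{j+1}\bigr),
    \]
    where \(\lambda'\ge0\), with equality only if \(\lambda\in\{0,1\}\). The \(x\)-derivative of this limit is nonzero unless \(\theta=1\) and \(\lambda\in\{0,1\}\). In that case its value and gradient are those of the regular function \(a_j\) or \(a_{j+1}\). The claim follows by compactness. The same argument shows that the restriction of \(f_1\) to \(\{y=0\}\) is regular.

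    Now apply this construction to \(-f_1\) in the variable \(y\), with a cutoff equal to \(1\) near \(\supp\chi\), and change the sign of the result. No condition on restrictions to \(\{x=0\}\) is needed this time. Call the new function \(\tilde f\), and the new data \(\tilde\tau,\tilde\omega\). For \(r\ge R+1\), the function \(\tilde f\) is regular and independent of \(s\), so there are no tangencies.

    For \(r\le R+1\), the derivative \(\partial_y\tilde f\) has the sign of \(-\tilde\omega'(y)\). The derivative \(\partial_x\tilde f\) is a convex combination of values of \(\partial_xf_1\) with the same \(x\), so it has the sign of \(\omega'(x)\). Tangencies therefore occur only at the finitely many points with \(\omega'(x)=\tilde\omega'(y)=0\). The formula for \(m_j\) commutes with adding the same quantity to \(a_j\) and \(a_{j+1}\). Hence, near each of these points,
    \[
        \tilde f=\tau\omega(x)-\tilde\tau\tilde\omega(y)+(\text{a function of }s),
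    \]
    which has the form \eqref{eq:morse}. The origin is a saddle in the even case, and is not critical in the odd case.
\end{proof}

If \(q_p\) is indefinite, the tangencies over \(p\) satisfy (A1). If \(q_p\) is definite, we call them \emph{centers}.

\subsection{Branched coverings}

We use uniformization with smooth parameters in two standard forms \cite{AB,ES}. First, let \(\mu_b\) be a smooth family of smooth functions on \(\C\), supported in a fixed compact set, with \(|\mu_b|<1\). Then the unique solutions of \(\bar\partial w=\mu_b\,\partial w\) with \(w=\zeta+O(1/\zeta)\) at infinity form a smooth family of diffeomorphisms. Second, a smooth family of complex structures on the closed unit disk, parametrized by a ball, is carried to the standard structure by a smooth family of diffeomorphisms.

\begin{lemma}\label{lem:cover}
    Let \(M\) be closed, and let \(f\) be admissible on \(\C\times M\), with \(f=\re\zeta^d\) for large \(r\), where \(d\ge1\). There is a smooth map \(\Psi:\C\times M\to\C\) such that:
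    \begin{enumerate}[label=\textup{(\roman*)}]
        \item the maps \(\Psi(\cdot,b)\) are holomorphic for a smooth family of complex structures on \(\C\), which agrees with the given one near the tangencies;
        \item \(\Psi=\zeta^d\) for large \(r\);
        \item \(\re\Psi\) has the sign of \(f\) everywhere, and equals \(f\) near \(Z=\{f=0\}\).
    \end{enumerate}
    If \(M=S\) and the data are symmetric, we can arrange \(\Psi(-\zeta,-s)=(-1)^d\Psi(\zeta,s)\).
\end{lemma}

\begin{proof}
    \emph{Step 1: a neighborhood of \(Z\).} We look for a smooth function \(g\) such that \(g=\im\zeta^d\) for large \(r\), the map \(f+ig\) is holomorphic near the tangencies, and \(d_\zeta f\wedge d_\zeta g>0\) at the other points of \(Z\). These conditions survive partitions of unity in \(b\), and symmetrization. So it suffices to work near one \(b_0\in M\).

    By (A1) and (A2), the slice \(Z_{b_0}\) is a finite forest with \(2d\) ends at infinity. Orient its edges with \(\{f>0\}\) on the right. Near each vertex, take a harmonic conjugate of \(f\) depending smoothly on \(b\). It increases along the oriented edges. Since there are no cycles, we can add constants to these conjugates so that they extend to a function with positive derivative along every edge. As \(\im\zeta^d\) tends to \(+\infty\) on outgoing ends and to \(-\infty\) on incoming ends, this function can be taken equal to \(\im\zeta^d\) far away. Extend it smoothly, keeping the prescribed values near the vertices and infinity. The conditions then hold for all \(b\) near \(b_0\).

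    Put \(\Phi\coloneqq f+ig\). Near the points of \(Z\) which are not tangencies, pull back the standard complex structure by \(\Phi(\cdot,b)\). For small \(\delta\) and large \(R\), the maps \(\Phi(\cdot,b)\) are now holomorphic and nowhere locally constant on the preimage of
    \[
        \{|\re w|<\delta\}\cup\{|w|>R\}.
    \]

    \emph{Step 2: the complementary disks.} Choose a strictly increasing family of smooth closed disks \(K_\tau\), \(0\le\tau\le1\), in the open right half-plane, whose interiors contain \(\{\re w\ge\delta,\ |w|\le R\}\). For each \(b\), all but finitely many of the curves \(\pm\partial K_\tau\) avoid the critical values of \(\Phi(\cdot,b)\). We can thus find closed balls \(M_1,\dots,M_N\) whose interiors cover \(M\), and \(\tau_1\le\dots\le\tau_N\), such that \(\pm\partial K_{\tau_i}\) contain no critical value for \(b\) near \(M_i\).

    Fix \(i\) and such a \(b\), and write \(K=K_{\tau_i}\). Each component of the preimage of \(\widehat\C\setminus(K\cup-K)\) in \(\widehat\C\) is mapped properly and holomorphically onto that set. It therefore contains the only preimage of \(\infty\). So the preimage is connected, and its complement is a disjoint union of smooth closed disks. These disks form trivial bundles over a neighborhood of \(M_i\). Each has a collar which covers a collar of \(K\) or \(-K\) under \(\Phi\).

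    \emph{Step 3: filling the disks.} We construct \(\Psi\) near \(M_1\cup\dots\cup M_i\) by induction. It will agree with \(\Phi\) outside the disks of Step 2 and near their boundaries, and it will map each disk to the same one of \(\pm K\) as \(\Phi\) does. Since \(\tau_{i-1}\le\tau_i\), the map already constructed near \(E\coloneqq M_1\cup\dots\cup M_{i-1}\) has these properties.

    Consider one of the disk bundles over a neighborhood of \(M_i\). Give its fibers a smooth family of complex structures, equal near \(E\) to those for which \(\Psi\) is holomorphic. Identify the fibers and the target conformally with the closed unit disk. Let \(e_1,\dots,e_m\) be the boundary points which \(\Phi\) maps to \(1\). The Blaschke products \(T\) of degree \(m\) with \(T^{-1}(1)=\{e_1,\dots,e_m\}\) are given by
    \[
        \frac{1+T(\xi)}{1-T(\xi)}=it_0+\sum_{j=1}^mt_j\,\frac{e_j+\xi}{e_j-\xi},
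        \qquad t_0\in\R,\quad t_1,\dots,t_m>0.
    \]
    Near \(E\), the map \(\Psi\) is of this form. The parameters range over a convex set, so we can choose a smooth family \(T\) which equals \(\Psi\) near \(E\).

    Both \(T\) and \(\Phi\) are \(m\)-fold coverings near the boundary circle. Hence \(\Phi=T\circ\kappa\) there, for a unique germ of diffeomorphism \(\kappa\) fixing \(e_1\). Near \(E\) it is the identity. In polar coordinates, with the angle lifted so that \(e_1\) is fixed, interpolate linearly between the identity and \(\kappa\). This is an isotopy of germs, because on the circle the Jacobian matrices are triangular with positive diagonal. Cutting off its generating vector field extends \(\kappa\) to a smooth family of diffeomorphisms of the disk, still the identity near \(E\). Define \(\Psi\coloneqq T\circ\kappa\). This completes the induction.

    In the symmetric case, choose each \(M_i\) disjoint from \(-M_i\), and copy each step over \(-M_i\).
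\end{proof}

The first use of Lemma \ref{lem:cover} is to replace an increasing family of planar regions by an admissible one.

\begin{lemma}\label{lem:fill}
    Let \(M\) be closed, and let \(f=f_t(\zeta,b)\) be regular on \(\C\times M\times[0,1]\). Suppose that \(\partial_tf\le0\), that \(f\) is independent of \(t\) near \(0\) and near \(1\), and that \(f=\re\zeta^d\) for large \(r\), where \(d\ge1\). Suppose also that \(f_0\) and \(f_1\) are admissible, and that \(\nabla_\zeta f_0\ne0\) on \(\{f_0\le0\}\). Then \(\{f=0\}\) is isotopic to an admissible hypersurface, through hypersurfaces which lie in \(\{f_1\le0\}\times[0,1]\) and are unchanged near \(t=0\), near \(t=1\), and for large \(r\). Near \(t=1\), the data in \textup{(A1)} are also unchanged.
\end{lemma}

\begin{proof}
    Apply Lemma \ref{lem:cover} to \(f_1\), and put \(h\coloneqq\re\Psi\). Choose \(R\) so that \(f=h=\re\zeta^d\) for \(r\ge R\), and choose \(L>\max_{r\le R}(|f|+|h|)\). Let \(0\le\chi\le1\) be a compactly supported radial cutoff, equal to \(1\) for \(r\le R\), with \(L|\nabla\chi|<dR^{d-1}\). Then \(\re\zeta^d+\lambda\chi\) has no critical point in \(\{r\ge R\}\) when \(0\le\lambda\le L\). So below we need only consider \(r<R\).

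    Let \(f\) be independent of \(t\) on \([0,2a]\) and on \([1-2a,1]\). Choose a smooth \(\Lambda:[0,1]\to[0,L]\), vanishing near \(0\) and on \([1-a,1]\), with \(\Lambda(a)=L\) and \(\Lambda'<0\) on \((a,1-a)\). For \(0<\theta\le1\), the function
    \[
        f+\theta\Lambda(t)\chi
    \]
    is regular. Indeed, its zeros with \(t\le a\) lie in \(\{f_0\le0\}\), its \(t\)-derivative is negative for \(a<t<1-a\), and it equals \(f\) for \(t\ge1-a\).

    Next, for \(t\ge a\) only, deform \(f+\Lambda\chi\) through
    \[
        (1-\theta)f+\theta h+\Lambda(t)\chi,\qquad 0\le\theta\le1.
    \]
    The zero set does not move near \(t=a\), by the choice of \(L\). It does not move for \(t\ge1-a\), by Lemma \ref{lem:cover}(iii). In between, the \(t\)-derivative is again negative. In both deformations, every zero has \(f\le0\) or \(h\le0\), and hence \(f_1\le0\).

    For \(t\le a\), the final slices have no tangencies and are isotopic to those of \(f_0\). For \(t\ge a\), they are defined by \(h+\Lambda(t)\chi\). This function is harmonic near its critical points, so it has no local extrema. Thus (A1) and (A2) hold.
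\end{proof}

\subsection{Removing centers and closed curves}

\begin{proposition}\label{prop:admissible}
    Every pattern is equivalent to an admissible pattern.
\end{proposition}

\begin{proof}
    Start with a pattern as in Lemma \ref{lem:morse}.

    \emph{Step 1: centers.} We treat one pair \(\pm p\in G\) at a time. Suppose that \(q_p\) is definite, say positive, and that \(M\coloneqq\{c_p=0\}\) is nonempty. It is a closed smooth hypersurface of \(S\). Let \(D\) be a small closed ellipse \(\{q_p(\zeta-p)\le\eta\}\), not containing \(0\), on which \eqref{eq:morse} holds. The cone over \(D\) is disjoint from its negative. We work in this cone and copy everything antipodally.

    Each slice has finitely many tangencies. By Sard's theorem, for each \(s\in M\) there is a ray transverse to \(Z_s\) which meets \(D\) only at its initial point and avoids \(G\). By compactness and Lemma \ref{lem:clear}, we may assume that there are disjoint rays \(\gamma_1,\dots,\gamma_d\) of this kind, and disks \(\sigma_i\) whose interiors cover \(M\), such that \(Z\) misses each \(\gamma_i\times\sigma_i\). The moves used for this do not touch \(D\). We choose the \(\sigma_i\) to be round balls centered on \(M\), in charts in which \(M\) is a hyperplane. There are then closed balls \(M_i\subset M\), whose interiors cover \(M\), with \(M_i\) interior to \(\sigma_i\).

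    Take a thin collar \(M\times[0,2]\subset S\), with coordinates \((b,t)\), in which \(c_p\) is an increasing function of \(t\) vanishing at \(t=1/4\). We may assume that \(|c_p|<\eta\) on it and that \(M_i\times[0,2]\subset\sigma_i\). Over the collar, \(Z_s\cap D\) is empty for \(t<1/4\) and is a small ellipse for \(t>1/4\). By an isotopy of these ellipses, make \(c_p\) constant for \(1/2\le t\le3/2\), keeping it nondecreasing.

    Place a thin wedge \(W_i\) around the far end of \(\gamma_i\). Let \(\alpha_i\) be the arc which runs from \(W_i\) along \(\gamma_i\) to \(\partial D\), and then towards \(p\) until it meets the constant ellipse, with its corner rounded. These arcs are disjoint and independent of \(s\). Perform band moves along them, in coordinates independent of \(s\). Choose the functions \(\beta_i\) so that:
    \begin{itemize}
        \item \(\beta_i\) is supported in the interior of \(M_i\times[1/2,3/2]\);
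        \item \(\beta_i\) is nondecreasing in \(t\) for \(t\le1\), and independent of \(t\) near \(t=1\);
        \item the sets \(\{\beta_i>1/2\}\) cover \(M\times\{1\}\).
    \end{itemize}
    For example, \(\{\beta_i\ge1/2\}\) can be a rounded cylinder over a ball slightly smaller than \(M_i\).

    Over \(M\times[0,1]\), consider only the region formed by the wedges \(W_i\), the inside of the ellipse, and the bands. It increases with \(t\): first the ellipse appears and grows, and then the bands do. By \eqref{eq:morse} and \eqref{eq:band}, it is a set \(\{f\le0\}\) with \(f\) regular, \(\partial_tf\le0\), and \(f\) independent of \(t\) near \(0\) and \(1\). At \(t=0\) it consists of \(d\) fixed disjoint wedges. After a fixed change of coordinates in the plane, we can therefore take \(f=\re\zeta^d\) far away, and \(f_0\) without critical points in the wedges. At \(t=1\) the ellipse is cut by at least one band in every slice, so \(f_1\) is admissible by (B2) and (B3).

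    Apply Lemma \ref{lem:fill}. Over \(\{b\}\times[0,1]\), the isotopy stays in the union of \(D\), the wedges, and thin neighborhoods of the arcs \(\alpha_i\) with \(b\in M_i\). Since \(M_i\times[0,1]\subset\sigma_i\), it meets no other part of the pattern. We obtain an equivalent pattern with no centers over \(\pm p\), and all new tangencies satisfy (A1). The form \eqref{eq:morse} persists near the other points of \(G\). After finitely many repetitions, (A1) holds everywhere.

    \emph{Step 2: closed curves.} Now let \(f\) be a defining function of the whole pattern satisfying (A1). All closed curves in slices lie in a fixed disk \(\{r\le R\}\). By (A1), the functions \(f(\cdot,s)\) have no local extrema in some neighborhood of \(Z\). Every closed curve in \(Z_s\) encloses such an extremum. Hence it encloses a round disk of radius \(\eta_0\), where \(\eta_0>0\) is independent of \(s\).

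    For each \(s\), choose finitely many rays transverse to \(Z_s\) such that every disk of radius \(\eta_0/2\) in \(\{r\le R\}\) meets one of them. They remain transverse over a disk around \(s\). Cover \(S\) by the interiors of finitely many smaller disks of this kind, and perturb the rays so that their directions are distinct modulo \(\pi\). Apply Lemma \ref{lem:clear} to each ray, in disjoint sectors. Every closed curve in every slice is cut at least once. By (B2) and (B3), the resulting pattern is admissible.
\end{proof}

\subsection{Families of polynomials}

A \emph{polynomial family} of degree \(d\ge1\) is an expression
\[
    P(\zeta,s)=\sum_{j=0}^da_j(s)\zeta^j,
    \qquad a_j\in C^\infty(S;\C),\qquad a_j(-s)=(-1)^{d-j}a_j(s),
\]
such that \(a_d\) is a nonzero constant and \(\re P\) is regular on \(\C\times S\). We shall use the following observation.

\begin{enumerate}
    \item[\((*)\)] Suppose that \(r^{-d}f\) and its \(\phi\)-derivative are sufficiently close to those of \(\re(a_de^{id\phi})\) for \(r\) in some interval. Then \(\partial_\phi f\ne0\) at the zeros of \(f\) there. The hypothesis is preserved by convex combinations with weights depending on \(r\).
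\end{enumerate}

By \((*)\), cutting off the lower-order terms of \(\re P\) at a large radius gives a pattern. Its equivalence class \([P]\) does not depend on the cutoff. It is also unchanged by \(C^1\)-small perturbations of \(a_0,\dots,a_{d-1}\) which respect their parities.

\begin{proposition}\label{prop:polynomial}
    Every nonempty pattern belongs to \([P]\) for some polynomial family \(P\).
\end{proposition}

\begin{proof}
    By Proposition \ref{prop:admissible}, we may assume that the pattern \(Z\) is admissible. A nonempty slice then has ends at infinity, so \(|\Theta|=2d\ge2\). Moving these ends by an isotopy, we may take the defining function to be \(\re\zeta^d\) for large \(r\).

    Let \(\Psi\) be given by Lemma \ref{lem:cover}, and let \(\mu_s\) be the Beltrami coefficient of its complex structure. For \(0\le\theta\le1\), let \(w_s^\theta\) be the normalized solution with coefficient \(\theta\mu_s\). Then \(\Psi(\cdot,s)\circ(w_s^1)^{-1}\) is entire and asymptotic to \(\zeta^d\). So it is a monic polynomial \(P(\cdot,s)\), depending smoothly on \(s\). By uniqueness, \(w^\theta_{-s}(-\zeta)=-w_s^\theta(\zeta)\), which gives the parities of the coefficients.

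    The maps \(w_s^\theta\) define an equivariant isotopy from \(Z\) to \(\{\re P=0\}\). The transported defining functions satisfy \((*)\) for large \(r\), uniformly in \(\theta\). Cutting them off gives an isotopy of patterns.
\end{proof}

The coefficients \(a_j\) may be too complicated to extend to polynomials of degree \(d-j\) on \(\R^{n-1}\). The next lemma makes room for them.

\begin{lemma}\label{lem:raise}
    Let \(P\) be a polynomial family of degree \(d\). There are nonzero \(a,b\in\C\) such that
    \[
        P^+\coloneqq P+a\,s_1\zeta^{d+1}+b\,\zeta^{d+2}
    \]
    is a polynomial family and \([P^+]=[P]\).
\end{lemma}

\begin{proof}
    We may rotate and dilate \(\zeta\), and multiply \(P\) by positive constants. So assume that the leading term of \(\re P\) is \(\im\zeta^d/d\). For \(0\le\theta\le2\), set
    \[
        F_\theta\coloneqq\delta^d\re P(\zeta/\delta,s)-\im\frac{\zeta^{d+2}}{d+2}
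        +\eps\re\bigl(s_1\zeta^{d+1}+\theta\zeta^{d+2}\bigr).
    \]
    We choose a small radius \(r_0\), then \(\eps\) small, and then \(\delta\ll\eps\). It suffices to show that \(F_0\) is regular and represents \([P]\).

    On \(\{r\le r_0\}\), the terms of degree greater than \(d\) create no singular zeros, even when multiplied by a radial cutoff equal to zero near the origin. For \(R\delta\le r\le r_0\), with \(R\) large and fixed, this follows from \((*)\). For \(r\le R\delta\), these terms tend to zero in \(C^1\) after rescaling.

    On \(\{r\ge r_0\}\), the function \(F_\theta(\cdot,s)\) is a small perturbation of \(\im Q\), where
    \[
        Q(\zeta)\coloneqq\frac{\zeta^d}{d}-\frac{\zeta^{d+2}}{d+2},
        \qquad Q'(\zeta)=\zeta^{d-1}(1-\zeta^2).
    \]
    It has exactly two critical points there, which are nondegenerate saddles near \(\pm1\). The critical value near \(1\) is \(\eps(s_1+\theta)+o(\eps)\), in the \(C^2\) sense in \((s,\theta)\). Hence \(F_\theta\) is regular except for one value of \(\theta\), close to \(1\). At that value it has one antipodal pair of singular zeros. One of them is near \(\zeta=1\), \(s_1=-1\), where \(s_1\) has a nondegenerate minimum. As in (B1), the hypersurface \(\{F_0=0\}\) is obtained from \(\{F_2=0\}\) by joining the two local sheets with a tube at each of these points.

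    It remains to identify \(\{F_2=0\}\). By the maximum principle, \(\{\im Q=0\}\) is a forest with \(2d+4\) ends. The component containing the real axis has \(2d\) branches at \(0\) and four at each of \(\pm1\). It thus has \(2d+4\) ends, and is the whole forest. For \(\theta=2\), each crossing is resolved in the same way for all \(s\), and this remains true as the term containing \(s_1\) is turned off. Outside the small disk, the resolved forest consists of \(2d\) arcs running from the disk to infinity, and two lines bounding opposite regions which are wedges up to isotopy.

    Therefore \(F_2\) represents a pattern in \([P]\) together with the boundaries of two antipodal balls disjoint from it. Each tube joins one of these spheres to that pattern. Hence \(F_0\) represents \([P]\).
\end{proof}

\subsection{The harmonic correction}

Let \(\Delta'\) be the Laplacian in all or some of the variables \(z\). For a polynomial \(A(z)\) and \(j\ge0\), define
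\begin{equation}\label{eq:H}
    H_j[A]\coloneqq\zeta^j\sum_{l\ge0}\frac{(-1)^l\,j!}{4^l\,l!\,(l+j)!}\,|\zeta|^{2l}(\Delta')^lA .
\end{equation}
The sum is finite. Since \(\Delta_\zeta(\zeta^j|\zeta|^{2l})=4l(l+j)\zeta^j|\zeta|^{2l-2}\), we have \((\Delta_\zeta+\Delta')H_j[A]=0\). Given polynomials \(A_0,\dots,A_k\), put
\begin{equation}\label{eq:u}
    u_\eps\coloneqq\re\sum_{j=0}^k\eps^{k-j}H_j[A_j].
\end{equation}
Then \((\Delta_\zeta+\Delta')u_\eps=0\), and, coefficient by coefficient,
\begin{equation}\label{eq:limit}
    \eps^{-k}u_\eps(\eps\zeta,z)\longrightarrow\re\sum_{j=0}^kA_j(z)\zeta^j
    \qquad\text{as }\eps\to0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
    By Proposition \ref{prop:polynomial}, the hypersurface \(\Sigma\) is represented by a polynomial family of some degree \(d\), and \(d\) has the parity of \(\Sigma\). After a \(C^1\)-small perturbation, \(a_0,\dots,a_{d-1}\) are polynomials in \(s\) of the correct parities, of degree at most \(L\), say.

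    Let \(k\ge d+L\) with \(k\equiv d\pmod2\). Repeated use of Lemma \ref{lem:raise} gives a family of degree \(k\) in the same class, with the same \(a_0,\dots,a_{d-1}\). For \(j\ge d\), its coefficient \(a_j\) is constant if \(k-j\) is even, and linear if \(k-j\) is odd. Multiplying monomials by powers of \(|z|^2\), we extend every \(a_j\) to a homogeneous polynomial \(A_j(z)\) of degree \(k-j\). Set
    \[
        v\coloneqq\re\sum_{j=0}^kA_j(z)\zeta^j .
    \]
    This homogeneous polynomial is regular on \(S^n\setminus\mathcal C\). It is also regular along \(\mathcal C\), where it restricts to \(\re(a_k\zeta^k)\). Cutting off its other terms near \(\mathcal C\) is now a smooth deformation on all of \(S^n\), and it preserves regularity by \((*)\). So \(\{v=0\}\cap S^n\) is equivariantly isotopic to \(\Sigma\).

    The polynomial \(u_\eps\) in \eqref{eq:u} is homogeneous of degree \(k\). By \eqref{eq:limit}, for small \(\eps\) the zero set of \(u_\eps(\eps\zeta,z)\) in \(\RP^n\) is nonsingular and isotopic to that of \(v\). The projective transformation \((\zeta,z)\mapsto(\eps\zeta,z)\) is isotopic to the identity. Hence \(u=u_\eps\) satisfies (i) and (ii). Taking \(\Delta'\) in all the variables \(z\), or in all but the last, gives the two assertions.
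\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:frequency}]
    Here \(z\in\R^{n-2}\), \(d\coloneqq n-1\), and no symmetry is imposed. Assume that \(U\subset\{|z|<1/4\}\). Take a collar \(\partial U\times[0,2]\) in this ball, with \(\partial U\) at \(t=1/4\) and \(t\) increasing inwards. Write \(U=\{c\ge0\}\), where \(c\) is regular, is a nondecreasing function of \(t\) on the collar, and equals \(1\) for \(t\ge1/2\) and on the rest of \(U\). The hypersurface \(\{|\zeta|^2=c(z)\}\) is diffeomorphic to \(\partial(U\times D^2)\).

    Triangulate \(U'\coloneqq U\setminus\{t<1\}\). For \(j=0,\dots,n-2\) in turn, cover the parts of the \(j\)-simplices not yet covered by the interiors of pairwise disjoint disks. For boundary simplices use rounded cylinders in the collar, as in Proposition \ref{prop:admissible}, and for the others use disks interior to \(U'\). Since \(U'\) is connected and has dimension at least two, the disks with the same \(j\) can be joined into one disk by a tree of thin tubes inside \(U'\). We obtain \(d\) disks whose interiors cover \(U'\).

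    Join \(d\) disjoint wedges to the circle \(\{|\zeta|=1\}\) by band moves over these disks, with \(\beta_i\) nondecreasing in \(t\le1\) and independent of \(t\) near \(1\). Every slice over \(U'\) is now cut. Applying Lemma \ref{lem:fill} on \(\partial U\times[0,1]\) gives an admissible hypersurface, whose slices are constant for \(|z|\ge1/4\). Its part over \(\{|z|<1/2\}\) is the connected sum of \(\partial(U\times D^2)\) with \(d\) copies of \(\R^{n-1}\), which is the required manifold.

    Extend the family to the one-point compactification of \(\R^{n-2}\). By Lemma \ref{lem:cover}, uniformization and polynomial approximation, we may replace it over \(\{|z|\le1/2\}\) by the zero set of a regular function
    \[
        v=\re\Bigl(\zeta^d+\sum_{j<d}A_j(z)\zeta^j\Bigr),
    \]
    where the \(A_j\) are polynomials and there are no tangencies for \(1/4\le|z|\le1/2\). Define \(u_\eps\) by \eqref{eq:u}, with \(k=d\), \(A_d=1\) and \(\Delta'=\Delta_z\). Then \(u_\eps\to\re\zeta^d\), so \(\mathcal N_1(u_\eps)\to d<n\).

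    Write \(\eps^{-d}u_\eps(\eps\zeta,z)=v+e_\eps\). In these coordinates \(B_{1/2}(0)\) becomes the ellipsoid \(\{\eps^2|\zeta|^2+|z|^2<1/4\}\). By \eqref{eq:H}, on this ellipsoid
    \[
        |e_\eps|+|\partial_\phi e_\eps|\le C(1+r)^{d-1},
    \]
    and \(e_\eps\to0\) in \(C^1\) on bounded sets. We claim that for small \(\eps\) the zero sets of \(v+\theta e_\eps\), \(0\le\theta\le1\), are regular and transverse to the boundary. For \(r\ge R\), with \(R\) large and fixed, this follows from \((*)\), because \(\partial_\phi\) is tangent to the boundary. For \(r\le R\), the boundary converges to \(\{|z|=1/2\}\), where \(v\) has no tangencies. This proves the claim.

    The nodal set in \(B_{1/2}(0)\) is therefore diffeomorphic to the part of \(\{v=0\}\) in the ellipsoid. By the same argument, \(\{v=0\}\) is transverse to all the ellipsoids \(\{\delta^2|\zeta|^2+|z|^2=\varrho^2\}\) with \(0<\delta\le\eps\) and \(1/3\le\varrho\le1/2\). Their interiors exhaust \(\C\times\{|z|<1/2\}\), so the diffeomorphism type is as stated.
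\end{proof}

\begin{remark}
    The degree in Theorem \ref{thm:main} comes from compactness and polynomial approximation, and we do not estimate it in terms of \(\Sigma\). In contrast, the frequency in Theorem \ref{thm:frequency} depends only on the number of wedges, however complicated the coefficients \(A_j\) are. This is why one frequency bound accommodates infinitely many topological types. We do not determine all the types which occur below a given frequency.
\end{remark}

\end{document}
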